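# Non-existence of non-constant entire minimizers of the Allen–Cahn energy in planar random media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Liouville theorem for the Allen–Cahn energy with random coefficients on $\mathbb R^2$: almost surely, the two pure phases are the only entire minimizers. Nothing is assumed about the direction, shape or number of interfaces, and the disorder may be arbitrarily weak or strong. The result covers rotation-invariant Poisson media, including two-valued ones. Most of the argument applies to every isotropic medium with a finite range of dependence, and we isolate the one further property that it requires.

## 1. Introduction

The Allen–Cahn energy is the basic continuum model of coexistence between two phases. Its entire minimizers are the states whose energy cannot be lowered by a change in a bounded region. In a homogeneous medium there is a minimizer with a flat interface in every direction, and in dimensions up to seven these are the only non-constant ones [17]. Minimizers with an interface near a prescribed hyperplane persist in periodic media. This was shown by Caffarelli and de la Llave [8] for sharp interfaces and by Valdinoci [18] for diffuse ones.

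In a stationary random medium the energy homogenizes to a surface tension [14, 15], but homogenization does not decide whether a minimizing interface can exist in infinite volume. Morfe [15] points out that the existence of plane-like minimizers in random media is unclear. For related energies, Braides [6] and Bach and Ruf [3] built special almost periodic and ergodic media in which confinement to a strip fails. Those examples leave room for interfaces that wander, or that select an exceptional direction depending on the medium.

In the plane, the sharp-interface counterpart of the problem is Furstenberg's question about bi-infinite geodesics in first-passage percolation [12]. Prescribed directions were excluded, under various hypotheses, in [1, 13]. All directions were treated at once for solvable last-passage models in [4, 5, 11]. A recent preprint of OpenAI [16] does so for first-passage percolation on $\mathbb Z^2$ with nonatomic i.i.d. weights under a moment condition. These proofs work with paths, which can be cut and rejoined at no cost. An Allen–Cahn interface is not a geodesic: its distant parts interact, and cutting it costs an amount of energy that is not uniformly bounded.

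We settle the diffuse-interface problem for isotropic planar media. Theorem 5.2 shows that every entire minimizer is constant. It shows more generally that a state which minimizes the energy up to an additive constant has finite total energy.

Several devices come from the work on geodesics. Trapping the increments of an energy profile along a line between two reference profiles is the method of Balázs, Busani and Seppäläinen [4], put in general form by Groathouse, Janjigian and Rassoul-Agha [11]. The closest earlier work is [16]. It charges energy gaps to the length of an interval of directions, uses independent half-planes to handle exceptional directions, and excludes forks by counting. Lemmas 5.6, 5.8 and 5.10 are analogues of those steps, the last in the spirit of Burton and Keane [7]. The argument of [16] rests on uniqueness of geodesics and on the structure theory of [1]. Neither is available here, and Propositions 4.1 and 5.3 take their place.

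## 2. Setting and the main result

A *medium* is a pair of Borel functions $a:\mathbb R^2\to[a_*,a^*]$ and $\theta:\mathbb R^2\to[\theta_*,\theta^*]$, where the four bounds are positive constants. Throughout, the medium is a jointly measurable random field satisfying:

**(H)** Its law is invariant under translations and rotations. Its restrictions to sets at distance greater than some $r_0$ are independent. With positive probability, $(a,\theta)(0)\ne(a_*,\theta_*)$.

A *configuration* is a continuous function $V\in H^1_{\rm loc}$ with values in $[-1,1]$, defined on $\mathbb R^2$ unless we say otherwise. Put
$$W(u)=\tfrac14(1-u^2)^2,\qquad e(V)=\tfrac12a|\nabla V|^2+\theta W(V),\qquad E(V;A)=\int_Ae(V).$$
Let $[V]$ be the set of configurations that equal $V$ outside a bounded set. Energy differences within $[V]$ are well defined, and the *defect* of $V$ is
$$\operatorname{def}V=\sup_{V'\in[V]}\bigl(E(V)-E(V')\bigr).$$
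An *entire minimizer* is a configuration with defect zero. Continuity is no restriction, because an $H^1_{\rm loc}$ minimizer solves $\operatorname{div}(a\nabla V)=\theta W'(V)$.

Let $\Pi$ be a homogeneous Poisson process. Let $\varphi\ge0$ be a bounded, radial, compactly supported Borel function with positive infimum near the origin, and set $X(z)=\sum_{p\in\Pi}\varphi(z-p)$. A *Poisson medium* is a non-deterministic medium $(a,\theta)=(\alpha_1(X),\alpha_2(X))$, where $\alpha_1,\alpha_2$ are both nondecreasing or both nonincreasing. An example is the medium with $a\equiv1$ in which $\theta$ takes one value on a union of Poisson discs and another value elsewhere.

**Theorem 2.1.** *In a Poisson medium, almost surely the only entire minimizers are the constants $1$ and $-1$.*

**Corollary 2.2.** *In a Poisson medium, fix $\varepsilon>0$. The probability that some minimizer $U$ on the disc $B_N$, with arbitrary boundary values in $[-1,1]$, has $\inf_{B_1}|U|\le1-\varepsilon$ tends to zero as $N\to\infty$.*

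Both statements follow from Theorem 5.2, which holds under (H) and Assumption 5.1. The hypotheses enter as follows.

a) Rotation invariance makes the surface tension Euclidean and lets us work with nearly horizontal interfaces. We do not treat anisotropic media such as the random checkerboard.

b) Assumption 5.1 says that the medium can be softened on a disc. It is used only in Lemmas 5.5 and 5.6. No continuity of the distribution of the coefficients is needed.

**Organization of the paper.** Section 3 introduces energies with boundary conditions. Section 4 proves that every interface has an asymptotic direction, and Section 5 excludes directed interfaces. Appendix A derives what we need from homogenization. Appendix B finds lines along which an interface can be cut at bounded cost. Appendix C checks the hypotheses for Poisson media.

### 2.1. Notation

Points are $z=(z_1,z_2)$, the standard basis is $e_1,e_2$, and $B_r(z)$ is an open disc, with $B_r=B_r(0)$. Constants $c,C>0$ depend only on the law of the medium unless other arguments are shown. The *cost* of a modification is the increase in energy. We write $\rho^\pm(V)=e(V)+|V\mp1|^2$ and $\Delta h(z)=h(z+e_2)-h(z)$.

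The probability space is complete. Events that assert the existence of configurations with given Borel properties are analytic, hence measurable.

## 3. Energies with boundary conditions

We use two ways of modifying a configuration. Given configurations $V,Q$ and a closed set $A$, let $\chi=(1-\operatorname{dist}(\cdot,A))^+$. To *overwrite $V$ by $Q$ on $A$* is to replace it by $V'=(1-\chi^2)V+\chi^2Q$. This changes nothing where $V=Q$ or at distance at least one from $A$.

**Lemma 3.1.** *Pointwise almost everywhere, $e(V')\le e(V)+C\bigl(e(Q)+|V-Q|^2\bigr)$.*

*Proof.* By convexity, $|\nabla V'|^2\le(1-\chi^2)|\nabla V|^2+|\chi\nabla Q+2(Q-V)\nabla\chi|^2$. Since $\sqrt W$ is $1$-Lipschitz, $W(V')\le2W(Q)+2|V-Q|^2$. ∎

Taking $Q\equiv1$ gives
$$E(V;B_r)\le\operatorname{def}V+Cr,\qquad r\ge1.\tag{3.1}$$

A curve of length at least one is *quiet* if $\int(|\partial_\tau V|^2+W(V))\le c_0$ along it, where $\partial_\tau$ is the tangential derivative. Fix $c_0$ so small that $|V|>1/2$ on every quiet curve. A quiet curve then has a sign. By Fubini's theorem, for $r\ge2$,
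$$E(V;B_r(z))\ge cr\quad\text{if no circle about $z$ with radius in $[r/2,r]$ is quiet.}\tag{3.2}$$

**Lemma 3.2.** *Let $\Omega$ be a disc, a rectangle, or an annular sector of opening in $[1,\pi]$, with all radii and sides at least $10$. Suppose $\partial\Omega$ is quiet with sign $\pm$. Then $V$ can be changed in $\Omega$ so that it equals $\pm1$ outside a collar of width $2$, and its energy in $\Omega$ is at most $C\int_{\partial\Omega}(|\partial_\tau V|^2+W(V))$. Moreover,*
$$\int_\Omega\rho^\pm(V)\le C(1+\operatorname{def}V)^2 .$$

*Proof.* Take the sign $+$. The boundary has a collar that is uniformly bi-Lipschitz to $\partial\Omega\times[0,1]$. Linear interpolation to $1$ across the collar proves the first claim. It also gives $E(V;\Omega)\le\operatorname{def}V+C$.

The function $\phi=\int_{V\wedge1/2}^{1/2}\sqrt W$ vanishes on $\partial\Omega$, so $\|\phi\|_{L^2(\Omega)}\le\|\nabla\phi\|_{L^1(\Omega)}\le CE(V;\Omega)$. This bounds the area of $\Omega\cap\{V\le0\}$. On $\{V>0\}$ we have $|V-1|^2\le4W(V)$. ∎

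Let $q(t)=(-1)\vee t\wedge1$. We say that $V$ has a *step at* $z$ if $V(z_1,\cdot)=q(\cdot-z_2)$. Suppose that, within distance one of a vertical line, $V$ equals $1$ above and $-1$ below an interval of heights of length $\ell\ge1$. Overwriting on that line then creates a step at any point of the interval at cost at most $C\ell$.

For $x,y\in\mathbb Z^2$ with $x_1<y_1$, consider configurations on $[x_1,y_1]\times\mathbb R$ that equal $\operatorname{sgn}z_2$ outside a bounded set. Let $T(x,y)$ be the infimum of the energy among those with steps at $x$ and $y$. We write $T(\psi,y)$ or $T(x,\psi)$ when one of the steps is replaced by other boundary values $\psi$.

Concatenation gives $T(x,z)\le T(x,y)+T(y,z)$. A sheared copy of $q$ gives $T(x,y)\le C|x-y|$. By Lemma 3.1, moving an endpoint by $e_2$ changes $T$ by at most $C$.

**Lemma 3.3.** *Let $\psi\ge\psi'$ be boundary values on the left side of a strip, and let $x$ lie below $y$ on its right side. Then*
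$$T(\psi,y)-T(\psi,x)\ge T(\psi',y)-T(\psi',x).$$
*The mirror statement holds for boundary values on the right side.*

*Proof.* If $w$ is admissible for $(\psi,y)$ and $w'$ for $(\psi',x)$, then $w\vee w'$ is admissible for $(\psi,x)$ and $w\wedge w'$ for $(\psi',y)$. Also $e(w\vee w')+e(w\wedge w')=e(w)+e(w')$. ∎

The next proposition is proved in Appendix A.

**Proposition 3.4.** *There is a constant $\sigma>0$ such that the following hold almost surely.*

(a) *If $x^n/n\to\xi$ and $y^n/n\to\zeta$ with $\xi_1<\zeta_1$, then $T(x^n,y^n)/n\to\sigma|\zeta-\xi|$.*

(b) *Suppose $\sup_k\operatorname{def}V_k<\infty$ and $r_k\to\infty$. Along a subsequence, $V_k(r_k\,\cdot)$ converges in $L^2_{\rm loc}$ to a constant $\pm1$ or to a function $\operatorname{sgn}(z\cdot\nu-b)$. The measures $r_k^{-1}E(V_k;r_k\,\cdot)$ converge vaguely to $\sigma$ times length on the jump set of the limit.*

Set $\mu(s)=\sigma\sqrt{1+s^2}$ and $\tau(z)=\mathbb E\,T(0,z)$. By bounded convergence, $\tau(z)=\sigma|z|+o(|z|)$ uniformly for $|z_2|\le z_1$. We next control increments of $T$ simultaneously on all scales. The averaging is of the kind used for Busemann functions in [9].

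**Lemma 3.5.** *Fix a rational $s\in(0,1/2)$ and $\varepsilon,\beta>0$. There are $\ell\in\mathbb N$ and $\delta>0$ such that, for infinitely many $N$, there are deterministic lattice points $u^\pm=(-N,u_2^\pm)$ with $|u^\pm_2\mp sN|\le\varepsilon N$ and the following property. With probability at least $1-\beta$,*
$$|T(u^\pm,ye_2)-T(u^\pm,0)|\le\sigma(s+\varepsilon)|y|\quad\text{for all }y\in\ell\mathbb Z,\ |y|\le\delta N/2.\tag{3.3}$$

*Proof.* Let $\xi=(1,s')$ with $s'=\pm s$. Take a small rational $\delta<\varepsilon$, then a large $k$ with $k\xi\in\mathbb Z^2$ and $\ell=\delta k\in\mathbb N$, and then any sufficiently large integer $M$. For $M<j\le2M$ and $|i|\le2M$ put $x_j=-jk\xi$, $y_i=i\ell e_2$ and
$$d_{ij}=T(x_j,y_i-k\xi)+T(y_i-k\xi,y_i)-T(x_j,y_i)\ge0.$$
The expectations telescope:
$$\frac1M\sum_j\mathbb E\,d_{ij}=\tau(k\xi)-\frac{\tau(2Mk\xi+y_i)-\tau(Mk\xi+y_i)}M\le C\delta^2k.$$
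In the last step the terms linear in $y_i$ cancel. By subadditivity,
$$T(x_j,y_{i\pm1})-T(x_j,y_i)\le d_{ij}+\bigl[T(y_i-k\xi,y_{i\pm1})-T(y_i-k\xi,y_i)\bigr].$$
The bracket is within $C\delta^2k$ of $\pm\mu'(s')\ell$ in $L^1$. Hence $X_{ij}=T(x_j,y_{i+1})-T(x_j,y_i)-\mu'(s')\ell$ satisfies $M^{-1}\sum_j\mathbb E|X_{ij}|\le C\delta\ell$ for $-2M\le i<2M$.

Call $(i,j)$ bad if the average of $|X_{\cdot j}|$ exceeds $\sigma\varepsilon\ell$ on some block of at most $M$ indices that starts at $i$ or ends at $i-1$. By the Hardy–Littlewood inequality, the probability of being bad, averaged over $j$ and $|i|\le M$, is at most $C\delta/\varepsilon$. For small $\delta$ we can therefore choose one $j$, and one $i$ for each sign, so that the two probabilities sum to less than $\beta$. Put $N=jk$ and, for each sign, translate $y_i$ to the origin. ∎

## 4. Asymptotic directions of interfaces

For $D\ge10$, let $\mathcal V_D$ be the set of configurations with defect at most $D$ for which no circle about the origin of radius at least $D$ is quiet.

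**Proposition 4.1.** *Almost surely, for every $D$, each $V\in\mathcal V_D$ has a unit vector $\nu(V)$ such that, for all $\varepsilon>0$,*
$$\sup_{V\in\mathcal V_D}\ \int_{\{\pm z\cdot\nu(V)\ge\varepsilon|z|\}}\rho^\pm(V)<\infty.$$

Fix $D$ and a medium for which Proposition 3.4 holds. By (3.2), any limit of rescaled elements of $\mathcal V_D$ jumps across a line through the origin. So there are unit vectors $\nu_r=\nu_r(V)$ and a function $\eta(r)\to0$, independent of $V\in\mathcal V_D$, such that
$$r^{-2}\int_{B_r}|V-\operatorname{sgn}(z\cdot\nu_r)|^2+r^{-1}E\bigl(V;B_r\cap\{|z\cdot\nu_r|\ge\eta(r)r\}\bigr)\le\eta(r).\tag{4.1}$$
In particular, $\nu_r$ *varies slowly*: $|\nu_r-\nu_{r'}|\to0$, uniformly in $V$, when $r,r'\to\infty$ with $r/r'$ bounded above and below.

**Lemma 4.2.** *For $\varepsilon\in(0,1/2]$ there is $n_1$ with the following property. Suppose $V\in\mathcal V_D$, $n_1\le n\le M$, and a unit vector $\nu$ satisfies $|\nu_r-\nu|\le\varepsilon/8$ for all $r\in[n,M]$. Then the integral of $\rho^\pm(V)$ over $\{n\le|z|\le M,\ \pm z\cdot\nu\ge\varepsilon|z|\}$ is at most $C(D)$.*

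*Proof.* We treat the sign $+$. Let $r\in[n/2,2M]$. By (4.1) and slow variation, the sector $\{r/4\le|z|\le4r,\ z\cdot\nu\ge\varepsilon|z|/4\}$ carries energy $o(r)$. Fubini's theorem gives a sector with quiet boundary between this one and $\{r/2\le|z|\le2r,\ z\cdot\nu\ge\varepsilon|z|/2\}$. By Lemma 3.2, the smaller sector carries energy at most $C(D)$.

Summing over dyadic $r$ shows that $e(V)/|z|$ has integral at most $C(D)/n$ over $\{n/2\le|z|\le2M,\ z\cdot\nu\ge\varepsilon|z|/2\}$. For large $n$, Fubini's theorem now gives a single sector with quiet boundary that contains the sector in the statement and has inner radius at most $3n/4$. Apply Lemma 3.2 to it. Its sign is $+$, because a bound on $\int\rho^-$ would contradict (4.1) at $r=n$. ∎

*Proof of Proposition 4.1.* Fix a rational $\varepsilon<10^{-3}$. Choose finitely many rotated frames such that every unit vector is within $\varepsilon$ of $e_2$ in one of them. Apply Lemma 3.5 with $s=13\varepsilon$ in all these frames and let $\beta\to0$. By Fatou's lemma, almost surely there are $\ell$, $\delta$ and an infinite set $\mathcal N$ such that (3.3) holds in every frame for every $N\in\mathcal N$.

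We claim that, for some $n_0$,
$$|\nu_r-\nu_N|\le40\varepsilon\quad\text{whenever }V\in\mathcal V_D,\ N\in\mathcal N,\ n_0\le r\le N.\tag{4.2}$$
Since $\varepsilon$ is arbitrary, the claim implies that $\nu_r$ converges uniformly on $\mathcal V_D$. Lemma 4.2 and (3.1) then give the proposition.

Suppose (4.2) fails, and consider the supremum of the offending radii. By slow variation there is a sequence of triples $(V,n,N)$, with integers $n\to\infty$, such that
$$n/N\to0,\qquad|\nu_n-\nu_N|\to40\varepsilon,\qquad|\nu_r-\nu_N|\le41\varepsilon\ \text{ for }r\in[n,N].$$
Along a subsequence we may work in one frame with $|\nu_N-e_2|\le\varepsilon$ and assume $\nu_n\to\nu$. The line $\nu^\perp$ has slope $s$ with $39\varepsilon\le|s|\le42\varepsilon$. We treat $s<0$. The other case is symmetric, using $u^-$ and a point below the origin.

Let $\gamma>0$ be small and let $\Lambda$ be a large constant. Eventually Lemma 4.2 applies to these three pairs of sectors:
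$$\{\gamma n\le|z|\le\Lambda N,\ \pm z_2\ge|z|/2\},\qquad\{\gamma n\le|z|\le3n,\ \pm z\cdot\nu\ge\gamma|z|\},$$
$$\{N/2\le|z|\le3N,\ \pm z_2\ge10\varepsilon|z|\}.$$
Overwrite $V$ by $\pm1$ on the set of points whose unit disc lies in the union of the sectors of that sign. This costs at most $C(D)$. At a further cost $C\gamma n$ we obtain $V^\circ\in[V]$ whose restriction to
$$\mathcal R=[-N,0]\times[-(\Lambda-2)N,(\Lambda-2)N]$$
has steps at $0$ and at $p=(-n,\lfloor-sn\rfloor)$. It equals $\pm1$ on the top and bottom of $\mathcal R$, and on the left side where $\pm z_2\ge11\varepsilon N$.

Choose $y\in\ell\mathbb Ze_2$ with $y_2/n\to\varepsilon$. Take competitors $w$ for $T(u^+,0)$ and $w'$ for $T(p,y)$ that are within $1$ of optimal. Their energies are at most $CN$. If $\Lambda$ is large, each has quiet horizontal cross-sections at heights in $\pm[N,\Lambda N/2]$. By Lemma 3.2 we may assume, at cost $C$, that both equal $\pm1$ above and below $\mathcal R$.

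Let $V_1$ equal $V^\circ$ to the left of $p$ and $w'$ to the right of $p$. On $\partial\mathcal R$ we have $V_1\vee w=V^\circ$, while $V_1\wedge w$ is admissible for $T(u^+,y)$. Therefore
$$\begin{aligned}E(V^\circ;\mathcal R)-\operatorname{def}V^\circ+T(u^+,y)&\le E(V_1;\mathcal R)+E(w;\mathcal R)\\&\le E(V^\circ;\mathcal R)-T(p,0)+T(p,y)+T(u^+,0)+C.\end{aligned}$$
Cancel $E(V^\circ;\mathcal R)$, divide by $n$, and use (3.3) and Proposition 3.4(a):
$$-14\sigma\varepsilon^2\le\mu(s+\varepsilon)-\mu(s)+C\gamma\le-37\sigma\varepsilon^2+C\gamma.$$
This is false for small $\gamma$. ∎

## 5. Non-existence of non-constant minimizers

**Assumption 5.1.** For every $r\in\mathbb N$, the medium can be coupled with a *softened medium* $(a_r,\theta_r)$ whose law is absolutely continuous with respect to that of $(a,\theta)$. The coupling satisfies $a_r\le a$ and $\theta_r\le\theta$ everywhere, with equality outside a bounded set. On $B_r$ it satisfies $a_r\le a_*+1/r$ and $\theta_r\le\theta_*+1/r$.

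Appendix C verifies this for Poisson media, so Theorem 2.1 is a special case of the next result.

**Theorem 5.2.** *Suppose* (H) *and Assumption 5.1 hold. Almost surely, every configuration satisfies $E(V;\mathbb R^2)\le\operatorname{def}V$. In particular, the only entire minimizers are $\pm1$.*

A *wall of slope $s$* is a configuration $V$ of finite defect with the following property. For every $\varepsilon>0$, outside some bounded set,
$$V(z)=\operatorname{sgn}(z_2-sz_1)\quad\text{whenever }|z_2-sz_1|\ge\varepsilon|z|.$$
The main task is to exclude walls of small slope.

For a wall $V$ and $z\in\mathbb Z^2$ define
$$f_V(z)=\lim_{N\to\infty}\bigl[T(V(-N,\cdot),z)-E(V;[-N,0]\times\mathbb R)\bigr],$$
$$g_V(z)=\lim_{N\to\infty}\bigl[T(z,V(N,\cdot))-E(V;[0,N]\times\mathbb R)\bigr].$$
Both sequences are nonincreasing and their sum is at least $-\operatorname{def}V$, so the limits are finite. Put $\Phi_V=f_V+g_V+\operatorname{def}V$ and
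$$\lambda_V(p,z)=\begin{cases}f_V(p)+T(p,z)-f_V(z),&p_1<z_1,\\ T(z,p)+g_V(p)-g_V(z),&p_1>z_1.\end{cases}$$
Then $\Phi_V(z)$ is the infimum of the defect over elements of $[V]$ with a step at $z$. Likewise, $\Phi_V(z)+\lambda_V(p,z)$ is the infimum over those with steps at both $p$ and $z$. In particular, $\Phi_V\ge0$ and $\lambda_V\ge0$.

The next proposition is proved in Appendix B. In it, $\sigma_*=\int_{-1}^1\sqrt{2a_*\theta_*W}$ is the surface tension of the constant medium $(a_*,\theta_*)$.

**Proposition 5.3.** (a) *$\sigma>\sigma_*$.*

(b) *There are constants $s_0\in(0,1/10)$, $L\in\mathbb N$ and $C_0\ge1$ such that the following holds almost surely. Let $V$ be a wall with slope in $J=[-s_0,s_0]$, let $A\subset\mathbb Z^2$ be finite, and let $z\in\mathbb Z^2$. For all large $n$, at least $0.99n$ of the lines $\{z_1-jL\}\times\mathbb Z$, $1\le j\le n$, lie to the left of $A$ and contain a point $p$ with $|p_2-z_2|\le nL$ and*
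$$\Phi_V(p)\le C_0,\qquad\lambda_V(p,x)\le C_0\ \text{ for all }x\in A.\tag{5.1}$$
*The same holds to the right.*

A point satisfying (5.1) is a *$(V,A)$-cut point*. Any two walls with slopes in $J$ have cut points on common lines arbitrarily far to either side.

We now compare walls of nearby slopes. Let $I=(s_1,s_2)\subset(-1,1)$ have rational endpoints. For $z\in\mathbb Z^2$ put $u_N(s)=z-(N,\lfloor sN\rfloor)$ and
$$m_I^-(z)=\liminf_{N\to\infty}\bigl[\Delta T(u_N(s_2),\cdot)(z)-\Delta T(u_N(s_1),\cdot)(z)\bigr].$$
With $v_N(s)=z+(N,\lfloor sN\rfloor)$, let $m_I^+(z)$ be the lower limit of $\Delta T(\cdot,v_N(s_1))(z)-\Delta T(\cdot,v_N(s_2))(z)$. Put $m_I=m_I^-+m_I^+$.

These fields are stationary and bounded, and they are nonnegative by Lemma 3.3. They are also superadditive: the sum over disjoint subintervals of $I$ is at most the value for $I$.

**Lemma 5.4.** *We have $\mathbb E\,m_I^\pm(z)\le\sigma|I|$. If walls $V,V'$ have slopes in $I$, then*
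$$|\Delta f_V-\Delta f_{V'}|\le m_I^-,\qquad|\Delta g_V-\Delta g_{V'}|\le m_I^+,\qquad|\Delta\Phi_V-\Delta\Phi_{V'}|\le m_I.$$

*Proof.* By Lemma 3.3 and stationarity, $k\mapsto\tau(N,k)$ is convex. Hence $\Delta\tau(N,\lfloor sN\rfloor)\to\mu'(s)$. Fatou's lemma gives $\mathbb E\,m_I^\pm\le\mu'(s_2)-\mu'(s_1)\le\sigma|I|$.

For large $N$, the trace of $V$ on the line through $u_N(s_1)$ lies between the steps at $u_N(s_1)$ and $u_N(s_2)$. By Lemma 3.3, $\Delta f_V(z)$ lies between the two increments that define $m_I^-(z)$, up to an error $o(1)$. The same holds for $V'$. The right side is symmetric. ∎

For $R\in\mathbb N$, call $z\in\mathbb Z^2$ an *$R$-gate* of a wall $V$ if

- **(G1)** $\Phi_V(z)\le R$;
- **(G2)** $\Phi_V(z+ke_2)\ge\Phi_V(z)+10C_0$ for all $|k|\ge R$;
- **(G3)** $\lambda_V(p,z)\le R$ whenever $p_1\ne z_1$ and $\Phi_V(p)\le10C_0$.

Let $\mathcal G_R(z)$ be the set of slopes in $J$ of walls that have $z$ as an $R$-gate. Let $\mathcal S_K(z)$ be the set of slopes in $J$ of walls with $\Phi_V(z)\le K$.

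**Lemma 5.5.** *Almost surely, for every $K$ and all large $r$, there is $R$ such that $\mathcal S_K(0)$ is contained in the set $\mathcal G_R(0)$ of the softened medium $(a_r,\theta_r)$.*

*Proof.* Tildes refer to the softened medium. Each slope in $\mathcal S_K(0)$ belongs to a wall $V$ with a step at $0$ and $\operatorname{def}V\le K+1$. Every estimate below is uniform over these walls. They belong to $\mathcal V_{K+10}$, and $\nu(V)$ is the upward normal to the line of that slope.

Suppose the two media agree outside $B_{r'}$, where $r'\ge1$. For $V'\in[V]$ put
$$d(V')=\operatorname{def}V'-(E-\tilde E)(V';B_{r'}).$$
Differences of $d$ are differences of $\tilde E$. If $V'$ equals $1$ or $-1$ throughout $B_{r'}$, then $d(V')\ge0$. Lemma 3.1 therefore gives $d\ge-Cr'$ on $[V]$. Lemma 3.2 gives a constant $C_1$, independent of $r$, such that
$$d(V')\ge-C_1\quad\text{if $V'$ has a quiet circle about $0$ of radius at least }r'+10.\tag{5.2}$$

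By Proposition 5.3(a) there is a Lipschitz profile $q_*$, equal to $\pm1$ outside a bounded interval, whose one-dimensional energy in the medium $(a_*,\theta_*)$ is some $\sigma'<\sigma$. Let $Q$ be $q_*(z\cdot\nu(V))$, modified near the origin to have a step there. By Proposition 4.1, $\int_{B_r}|V-Q|^2=o(r^2)$. So there is $t\in[r/2,r-1]$ with $\int_{B_{t+1}\setminus B_t}|V-Q|^2=o(r)$.

Overwrite $V$ by $Q$ on $\overline{B_t}$. The result $V_1$ still has a step at $0$. By Proposition 3.4(b), $E(V;B_t)=2\sigma t+o(r)$. Hence, for large $r$,
$$d(V_1)\le K+1-2(\sigma-\sigma')t+o(r)\le-C_1-10C_0-2.$$

Fix such an $r$. The lower bound on $d$ shows that $V$ is a wall in the softened medium and that $\tilde\Phi_V(0)\le Cr'$. This is (G1).

Now let $V'\in[V]$ have softened defect at most $\tilde\Phi_V(0)+10C_0+1$. Then $d(V')<-C_1$, so (5.2) puts $V'$ in $\tilde{\mathcal V}_D$ for some $D=D(r')$. By absolute continuity, Proposition 4.1 holds in the softened medium. It gives a bound, uniform in $V$ and $V'$, on
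$$\int_{\{\pm z_2\ge|z|/2\}}\rho^\pm(V').$$
By (3.2), a step at $ke_2$ would put energy at least $c|k|$ in one of these cones. This proves (G2) for large $R$. The same bound shows that overwriting $V'$ by $q(z_2)$ on the vertical axis has uniformly bounded cost. That operation preserves steps on the other lattice lines, which proves (G3). ∎

**Lemma 5.6.** *Almost surely all the sets $\mathcal S_K(z)$ are finite. If walls with slope in $J$ exist with positive probability, then $\mathbb P\{\mathcal G_R(0)\ne\varnothing\}>0$ for some $R$.*

*Proof.* Let $x,y$ be $R$-gates of walls $V,V'$ with slopes in $I$, and suppose $y$ is at least $R$ directly above $x$. By (G2), $\Phi_V-\Phi_{V'}$ increases by at least $20C_0$ from $x$ to $y$. So the sum of $m_I$ between them is at least $1$. It follows that
$$\#\{0\le k<n:\mathcal G_R(ke_2)\cap I\ne\varnothing\}\le R\Bigl(1+\sum_{0\le k<n}m_I(ke_2)\Bigr).$$
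Take expectations and let $n\to\infty$ to get $\mathbb P\{\mathcal G_R(0)\cap I\ne\varnothing\}\le2\sigma R|I|$. Cover $J$ by short intervals with bounded overlap and shrink them. Fatou's lemma gives $\mathbb E\,\#\mathcal G_R(0)\le CR$.

Thus every $\mathcal G_R(0)$ is almost surely finite. By absolute continuity this is also true in every softened medium, and Lemma 5.5 gives the first claim. Every wall has $\Phi_V(0)<\infty$, so Lemma 5.5 and absolute continuity also give the second. ∎

**Lemma 5.7.** *Almost surely, if $\mathcal G_R(0)\ne\varnothing$, then some slope belongs to $\mathcal G_R(ke_2)$ for infinitely many $k>0$.*

*Proof.* Identify $k$ with $ke_2$. Put $s(k)=\min\mathcal G_R(k)$ when this finite set is nonempty. Partition $J$ into $2^j$ intervals of equal length, and enclose each in a rational open interval $I$ at most twice as long.

Suppose $s(0)$ is defined. Let $y_j$ be the first $k>0$ with $s(k)$ in the same cell as $s(0)$; it exists by Poincaré recurrence. Put $M_j=\sum_{0\le k<y_j}m_I(k)$, where $I$ encloses that cell. For a fixed cell, the intervals between successive visits are disjoint, so stationarity gives
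$$\mathbb E[M_j;\ s(0)\text{ lies in the cell}]\le\mathbb E\,m_I(0).$$
The sum over cells is bounded independently of $j$. By Fatou's lemma, $M_j\le M$ along a random subsequence, for some finite random $M$.

Let $V$ have slope $s(0)$ and gate $0$, and let $V_j$ have slope $s(y_j)$ and gate $y_j$. Along the subsequence, Lemma 5.4 and (G1) give
$$\Phi_{V_j}(0)\le\Phi_{V_j}(y_j)+\Phi_V(0)-\Phi_V(y_j)+M_j\le2R+M.$$
So the slopes $s(y_j)$ lie in the finite set $\mathcal S_{2R+M}(0)$. They converge to $s(0)$, and hence $s(y_j)=s(0)$ for some $j$. By stationarity, every $k$ at which $s$ is defined is followed by another with the same value. Iterate. ∎

It remains to exclude many gates with a common slope. Call $s$ *right-rigid* if $g_V-g_{V'}$ has oscillation at most $2C_0$ on $\mathbb Z^2$ for all walls $V,V'$ of slope $s$. Define *left-rigid* in the same way, using $f$.

**Lemma 5.8.** *Almost surely every $s\in J$ is left-rigid or right-rigid.*

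*Proof.* Suppose $g_V-g_{V'}$ is constant on each vertical line far enough to the right. Given a finite set $A$, take a $(V,A)$-cut point $p$ and a $(V',A)$-cut point on one such line. Let $\kappa$ be the constant on that line. For $x\in A$,
$$g_V(x)\ge T(x,p)+g_V(p)-C_0\ge g_{V'}(x)+\kappa-C_0.$$
Symmetrically, $g_V(x)\le g_{V'}(x)+\kappa+C_0$. So the oscillation is at most $2C_0$.

Now let $s$ be rigid on neither side. By the previous paragraph and Lemma 5.4, there are $z,z'\in\mathbb Z^2$ with $z'_1>z_1+r_0$, and a rational $\delta>0$, such that $m_I^-(z)\ge\delta$ and $m_I^+(z')\ge\delta$ for every $I\ni s$.

Fix $z,z',\delta$. The variable $m_I^-(z)$ depends on the medium to the left of $z$, and $m_I^+(z')$ on the medium to the right of $z'$. They are therefore independent. Cover $J$ by $C/\varepsilon$ intervals of length $\varepsilon$. The probability that such an $s$ exists is at most $(C/\varepsilon)(\sigma\varepsilon/\delta)^2$, which tends to zero with $\varepsilon$. ∎

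Let $V,V'$ have the same right-rigid slope, and put $H=\Phi_{V'}-\Phi_V$. Since $f_{V'}(z)-f_{V'}(p)\le T(p,z)$, we have
$$H(z)\le H(p)+\lambda_V(p,z)+2C_0\qquad\text{for }p_1<z_1.\tag{5.3}$$

A fork is a place where two such walls are still apart but are about to join. Precisely, $z$ is an *$(R,n_1)$-fork* if there are walls $V,V'$ with a common right-rigid slope in $J$, and a lattice point $z'$ with $0<z_1'-z_1\le n_1$, such that

- **(F1)** $z$ is an $R$-gate of $V$, and $\Phi_{V'}(z)-\Phi_V(z)>R+12C_0$;
- **(F2)** $\Phi_V(z')\le C_0$ and $\Phi_{V'}(z')\le4C_0$;
- **(F3)** for every $n\ge n_1$, at least $0.98n$ of the lines $\{z_1-jL\}\times\mathbb Z$, $1\le j\le n$, contain both a $(V,\{z,z'\})$-cut point and a $(V',\{z,z'\})$-cut point at heights within $nL$ of $z_2$.

**Lemma 5.9.** *Almost surely, if a right-rigid slope belongs to $\mathcal G_R(ke_2)$ for infinitely many $k>0$, then there is an $(R,n_1)$-fork for some $n_1$.*

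*Proof.* Choose gates $x_0,x_1,\dots$ of walls $V_0,V_1,\dots$ of that slope, going up the axis at spacings of at least $R$. Write $\Phi_i=\Phi_{V_i}$. Fix $k$ and let $A=\{x_0,\dots,x_k\}$.

For $i<j\le k$, take a $(V_i,A)$-cut point $p$ and a $(V_j,A)$-cut point $p'$ on a common line to the left. Between points of $A$, the increments of $\Phi_i-\Phi_j$ agree with those of $T(p,\cdot)-T(p',\cdot)$ up to $4C_0$. The latter function is monotone on the axis by Lemma 3.3. It must be nondecreasing, because $\Phi_i-\Phi_j$ gains at least $20C_0$ from $x_i$ to $x_j$. So every upward increment of $\Phi_i-\Phi_j$ in $A$ is at least $-4C_0$.

Write $\Phi_0-\Phi_k=(\Phi_0-\Phi_i)+(\Phi_i-\Phi_{i+1})+(\Phi_{i+1}-\Phi_k)$. This function gains at least $12C_0$ from $x_i$ to $x_{i+1}$. Summing over $i$,
$$(\Phi_0-\Phi_k)(x_k)+(\Phi_k-\Phi_0)(x_0)\ge12kC_0.$$
For large $k$, (F1) therefore holds with $(z,V,V')$ equal to $(x_0,V_0,V_k)$ or to $(x_k,V_k,V_0)$.

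Take $x$ with $\Phi_{V'}(x)\le C_0$, and let $z'$ be a $(V,\{z,x\})$-cut point on the right. By right-rigidity,
$$\Phi_{V'}(z')\le\Phi_{V'}(x)+\lambda_{V'}(z',x)\le C_0+\lambda_V(z',x)+2C_0\le4C_0.$$
This gives (F2). Proposition 5.3(b) gives (F3) for large $n_1$. ∎

**Lemma 5.10.** *Almost surely there are no forks.*

*Proof.* Fix $R$ and $n_1$, and let $\pi$ be the probability that $0$ is an $(R,n_1)$-fork. For $n\ge n_1$, consider the forks among the $n^2$ points $(iL,k)$, $0\le i,k<n$. Choose witnesses $V,V',z'$ for each. By (F3), each fork is *served* by at least $0.96n$ of the lines $\{-jL\}\times\mathbb Z$, $1\le j\le n$. This means that the line contains cut points $p$ for $V$ and $p'$ for $V'$ at heights in $[-3nL,3nL]$.

Fix such a line $\{t\}\times\mathbb Z$. Put $m_s=\inf_{I\ni s}m_I$ and
$$h_s(y)=\sum_{-3nL\le k<y}m_s(t,k),\qquad M_s=h_s(3nL).$$
Define $M_I$ in the same way from $m_I$. Give a served fork of slope $s$ the label $(s,\lfloor h_s(p_2)\rfloor,\lfloor h_s(p'_2)\rfloor)$.

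*The number of labels.* Let $H=\Phi_{V'}-\Phi_V$. By (F1) and (5.3), $H(p)>9C_0$, whereas $H(p')\le C_0$. So $M_s\ge1$, and at most $4M_s^2$ labels have slope $s$. Cover $J$ by $C/\varepsilon$ intervals $I$ of length $\varepsilon$. By superadditivity $\sum_{s\in I}M_s\le M_I$, so the number of labels is at most $4\sum_IM_I^2$.

*The number of forks with one label.* Let $\bar z$, with data $\bar V,\bar V',\bar z',\bar p,\bar p'$, have the same label as $z$. By Lemma 5.4,
$$(\Phi_{\bar V}-\Phi_V)(p)\le(\Phi_{\bar V}-\Phi_V)(\bar p)+1\le2C_0.$$
Apply (5.3), and repeat the argument for the primed walls. This gives
$$\Phi_{\bar V}\le\Phi_V+5C_0\quad\text{and}\quad\Phi_{\bar V'}\le\Phi_{V'}+5C_0\qquad\text{at }z\text{ and }z'.\tag{5.4}$$
The same holds with the two forks exchanged.

Suppose $\bar z_1>z_1'$. By (F2) and (5.4), $\Phi_{\bar V}(z')\le6C_0$ and $\Phi_{\bar V'}(z')\le9C_0$. Property (G3) gives $\lambda_{\bar V}(z',\bar z)\le R$. Then (5.3) gives $(\Phi_{\bar V'}-\Phi_{\bar V})(\bar z)\le R+11C_0$, contrary to (F1). By symmetry, $|z_1-\bar z_1|\le n_1$.

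Suppose next that $z_1=\bar z_1$ and $|z_2-\bar z_2|\ge R$. By (G2),
$$(\Phi_{\bar V}-\Phi_V)(z)+(\Phi_V-\Phi_{\bar V})(\bar z)\ge20C_0,$$
contrary to (5.4). So at most $(n_1+1)R$ forks share a label.

*Conclusion.* Sum over the $n$ lines and take expectations. The vertical shift is ergodic by (H), so the $L^2$ ergodic theorem and Lemma 5.4 give $\mathbb E\,M_I^2\le(12\sigma\varepsilon Ln)^2+o(n^2)$. Hence
$$0.96\,\pi n^3\le4n(n_1+1)R\sum_I\mathbb E\,M_I^2\le C(R,n_1)\,\varepsilon n^3+o(n^3).$$
Let $n\to\infty$ and then $\varepsilon\to0$ to get $\pi=0$. ∎

*Proof of Theorem 5.2.* Suppose walls with slope in $J$ exist with positive probability. By Lemmas 5.6 and 5.7, with positive probability some slope has infinitely many $R$-gates on the positive vertical axis. By Lemmas 5.9 and 5.10 this slope is not right-rigid. By their mirror images it is not left-rigid. This contradicts Lemma 5.8. So there are almost surely no such walls, and the same holds in any fixed rotated frame.

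Now let $V\in\mathcal V_D$. In one of finitely many fixed frames, $\nu=\nu(V)$ is the upward normal to a line with slope in $J$. By Proposition 4.1, choose $r_i\to\infty$ so that $\rho^\pm(V)$ has integral at most $2^{-i}$ over $\{|z|\ge r_i,\ \pm z\cdot\nu\ge|z|/i\}$. Let $S^\pm$ be the union of these sets over $i$. Overwrite $V$ by $\pm1$ on the points whose unit disc lies in $S^\pm$, and call the result $\hat V$.

If we overwrite only on those points that lie in $\overline{B_M}$, we get an element of $[V]$ that has defect at most $D+C$ and agrees with $\hat V$ on $B_{M-2}$. Since $M$ is arbitrary, $\operatorname{def}\hat V\le D+C$. Thus $\hat V$ is a wall with slope in $J$, which is impossible. So every $\mathcal V_D$ is empty.

A configuration $V$ of finite defect therefore has arbitrarily large quiet circles about the origin. By Lemma 3.2 its total energy is finite. There are then radii tending to infinity along which the integral defining quietness tends to zero. Lemma 3.2 now gives $E(V;\mathbb R^2)\le\operatorname{def}V$. ∎

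*Proof of Corollary 2.2.* The events decrease in $N$. On their intersection, interior Hölder and Caccioppoli estimates give a sequence of such minimizers that converges locally uniformly and in $H^1_{\rm loc}$. The limit is an entire minimizer other than $\pm1$. By Theorem 2.1, the intersection has probability zero. ∎

## Appendix A. Homogenization

The following theorem is due to Morfe [15, Theorem 1] for constant $\theta$, and to Marziani [14] for general stationary integrands. Under (H) the surface tension is deterministic by ergodicity and independent of direction by rotation invariance. Write $P(v;O)$ for the length of the jump set of $v\in BV(O;\{\pm1\})$.

**Theorem A.1.** *There is $\sigma>0$ such that almost surely the following hold for every bounded open Lipschitz set $O$ and every sequence $r_k\to\infty$.*

(i) *If $r_k^{-1}E(V_k;r_kO)$ is bounded, then $V_k(r_k\,\cdot)$ is precompact in $L^1(O)$, with limit points in $BV(O;\{\pm1\})$.*

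(ii) *If $V_k(r_k\,\cdot)\to v$ in $L^1(O)$, then $\liminf_k r_k^{-1}E(V_k;r_kO)\ge\sigma P(v;O)$.*

(iii) *Every $v\in BV(O;\{\pm1\})$ has a recovery sequence, meaning $Q_k$ with $Q_k(r_k\,\cdot)\to v$ and $r_k^{-1}E(Q_k;r_kO)\to\sigma P(v;O)$.*

By density, recovery sequences may be taken continuous.

*Proof of Proposition 3.4.* We begin with (b). By (3.1) and (i), pass to a subsequence along which the rescaled configurations converge to some $v$ and the rescaled energies to a measure $\mathfrak m$. By (ii), $\mathfrak m\ge\sigma P(v;\cdot)$.

Let $v'=v$ outside $B_t$, let $t'>t$, and let $Q_k$ be a recovery sequence for $v'$ on $B_{t'}$. There are of order $r_k$ disjoint unit annuli between the radii $tr_k$ and $t'r_k$. On one of them, $\int(e(Q_k)+|V_k-Q_k|^2)=o(r_k)$. Overwrite $V_k$ by $Q_k$ on the disc inside that annulus. Since the defects are bounded, we get $\mathfrak m(B_t)\le\sigma P(v';B_{t'})$.

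Taking $v'=v$ identifies $\mathfrak m$. General $v'$ shows that $v$ locally minimizes perimeter. In the plane, such a function is constant or jumps across a single straight line.

For the upper bound in (a), start from $q(z_2-h_n(z_1))$, where the graph of the affine function $h_n$ passes through $x^n$ and $y^n$. Overwrite it by a recovery sequence for the limiting half-plane. Do this on a rectangle inside the strip that covers all but a length $O(\varepsilon n)$ of the segment, with its boundary layer chosen as above. The resulting energy is at most $(\sigma|\zeta-\xi|+C\varepsilon)n+o(n)$.

For the lower bound, extend a nearly optimal configuration by its steps to a strip that is $\varepsilon n$ wider on each side. This costs $C\varepsilon n$. Any rescaled limit jumps at heights $\xi_2$ and $\zeta_2$ on the two added pieces. By the Gauss–Green formula its jump set has length at least $|\zeta-\xi|$. Apply (ii) and let $\varepsilon\to0$. ∎

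## Appendix B. Proof of Proposition 5.3

Let $L\ge r_0\vee10$ be even. A *square* is a closed square of side $L$ centered in $L\mathbb Z^2$. Let $\mathcal R$ be a rectangle made of squares centered in $[-nL,nL]^2$.

We consider functions $w$ that minimize the energy in $\mathcal R$ and satisfy $E(w;\mathcal R)\le2\sigma nL$. Their boundary values are those of a configuration equal to $1$ on the top and $-1$ on the bottom. Such $w$ are continuous up to the boundary [10, Chapter 8], and we extend them by $\pm1$ above and below $\mathcal R$. Put $Z=\{|w|\le1/2\}$, and call a square of $\mathcal R$ *active* if it meets $Z$.

**Lemma B.1.** *Every component of $Z$ reaches a vertical side of $\mathcal R$. There are at most $C_2n$ active squares, with $C_2$ independent of $L$.*

*Given $K$ and $\eta>0$, there is also $\beta>0$, independent of $L$, with the following property. Suppose squares are declared bad by a translation-covariant rule that depends on the medium within distance $KL$, and each is bad with probability at most $\beta$. Then almost surely, for all large $n$ and all such $\mathcal R$ and $w$, at most $\eta n$ active squares are bad.*

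*Proof.* A component in the interior would be surrounded by a Jordan curve disjoint from $Z$. Say $w>\kappa>1/2$ on this curve. Inside it, replace $w$ by $\min(1,2\kappa-w)$ wherever $w<\kappa$, as in the cut-off argument of [2]. This does not increase $|\nabla w|$, and it strictly lowers the potential energy. That contradicts minimality.

By (3.2), a point of $Z$ at distance more than $L$ from the vertical sides has energy at least $cL$ within distance $L$. This bounds the number of active squares. Together with the squares along $\partial\mathcal R$, they form a connected set of at most $Cn$ squares.

There are at most $e^{Cn}$ choices of such a set together with a subset. Any $\eta n$ squares include $\eta n/C(K)$ whose badness is independent. The Borel–Cantelli lemma applies once $\beta$ is small. ∎

*Proof of Proposition 5.3(a).* Put $b=a\theta-a_*\theta_*\ge0$. By (H), $\mathbb E\,b(0)>0$. Young's inequality gives
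$$e(w)\ge\sqrt{2a_*\theta_*W(w)}\,\partial_2w+c\bigl(bW(w)+|\partial_1w|^2\bigr).\tag{B.1}$$
Take $\mathcal R$ with $n$ columns and $2n+1$ rows, and boundary values $q(z_2)$. The construction in Appendix A gives $E(w;\mathcal R)\le(\sigma+o(1))nL$. The first term in (B.1) integrates to $\sigma_*L$ over each column.

Suppose a column has energy at most $\sigma_*L+1$. Then some vertical line in it has energy at most $\sigma_*+1$. On this line, $Z$ contains a segment of a fixed length $c_1>0$ inside one active square.

Call a square bad if the heights of its horizontal cross-sections with $\int b<1$ have measure more than $c_1/2$. By the finite range of dependence, this has probability at most $CLe^{-cL}$. On a cross-section that meets $Z$ and has $\int b\ge1$, either $1-w^2\ge3/8$ throughout, or $1-w^2$ oscillates by at least $3/8$. In both cases $\int(bW(w)+|\partial_1w|^2)\ge c/L$.

So every column without a bad active square has energy at least $\sigma_*L+c/L$. For a large fixed $L$, Lemma B.1 shows that at least half of the columns are of this kind. Hence $\sigma\ge\sigma_*+c/L^2$. ∎

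*Proof of Proposition 5.3(b).* Let $\eta>0$ be small. Choose $s_0$ with $\mu(s_0)\le(1+\eta)\sigma$, and put $K=\lceil C_2/\eta\rceil$.

The *stack* of a square consists of that square and the $K+1$ squares directly above and below it. Call a square bad if its stack carries a configuration of energy less than $(1-\eta)\sigma L$ that is below $-1/2$ on one square and above $1/2$ on another. After rescaling by $L$, any limit of such configurations jumps on almost every vertical line. By Theorem A.1(i) and (ii), the probability of being bad therefore tends to zero as $L\to\infty$. Fix $L$ so large that Lemma B.1 applies with this $\eta$.

By stationarity we may take $z=0$. Choose finitely many elements of $[V]$: one with defect at most $1$ and, for each $x\in A$, one with a step at $x$ and defect at most $\Phi_V(x)+1$. Fix $m$ so that $A$ lies to the right of the line $z_1=-mL$ and all these configurations agree with $V$ to its left. Let
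$$\mathcal R=[-(n+\tfrac12)L,-(m+\tfrac12)L]\times[-(n+\tfrac12)L,(n+\tfrac12)L],$$
and let $w$ minimize the energy in $\mathcal R$ with the boundary values of $V$.

Steps can be created in $V$ on both vertical sides at cost $o(n)$. Since $V$ has finite defect, Proposition 3.4(a) gives, for large $n$,
$$E(w;\mathcal R)\le E(V;\mathcal R)\le(1+2\eta)\sigma nL.$$

For large $n$, at least $(1-3\eta)n$ columns have at most $K$ active squares, none of them bad. In such a column, some run of active squares separates a square with $w<-1/2$ from one with $w>1/2$. Select the stack of a square in that run. It carries energy at least $(1-\eta)\sigma L$. So the energy outside the selected stacks is at most $6\eta\sigma nL$.

Suppose a point of $Z$ lies within distance one of the middle line of such a column, and at distance more than $L$ from its selected stack. By Lemma B.1 and (3.2), the column then has energy at least $cL$ outside the stack. This happens in at most $C\eta n$ columns. Also, at most $n/500$ columns have energy above $1000\sigma L$. If $\eta$ is small, at least $0.99n$ columns remain after we discard both kinds.

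In a remaining column, let $p$ be the center of the selected stack. Within distance one of the middle line, $w>1/2$ above and $w<-1/2$ below an interval of length at most $CKL$ about $p_2$. In those two regions $|w\mp1|^2\le4W(w)$. Overwriting on the middle line therefore creates a step at $p$ at cost at most $CKL$.

Set $C_0=CKL+1$. Insert this modified $w$ into each of the configurations chosen above. Their defects grow by at most $C_0-1$, and their steps in $A$ are preserved. This proves (5.1). The right side is symmetric. ∎

## Appendix C. Verifying the assumptions for Poisson media

Take $a_*=\inf\alpha_1$ and $\theta_*=\inf\alpha_2$. Condition (H) is immediate. Let $\varphi$ vanish outside $B_{r_1}$.

If $\alpha_1,\alpha_2$ are nondecreasing, delete the points of $\Pi$ in $B_{r+r_1}$. The result has the law of $\Pi$ conditioned on an event of positive probability, and the new medium equals $(a_*,\theta_*)$ on $B_r$.

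If they are nonincreasing, cover $B_r$ by finitely many small discs and add $k$ independent uniform points in each. The result is absolutely continuous with respect to $\Pi$. If the discs are small enough, then $X\ge ck$ on $B_r$. For large $k$ the new coefficients are within $1/r$ of $(a_*,\theta_*)$ there.

In both cases the coefficients can only decrease, and they change only in a bounded set. This is Assumption 5.1. ∎
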